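\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Sph}{\mathbf{S}^{N-1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent{\sc Step #1.}}

\begin{document}

\title[Uniqueness and mass gap for the $O(N)$ model]{Uniqueness and mass gap for the two dimensional $O(N)$ model for all $N\geq 3$ and all temperatures}
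\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $N\geq3$ and at every temperature, the spin $O(N)$ model on $\Z^2$ has a unique Gibbs measure, forgets arbitrary boundary conditions exponentially fast, and has a mass gap for all local observables. The gap of the full transfer operator equals the mass of the spin two-point function, and the free energy is smooth. Exponential decay of that two-point function was established recently, but the classical route from it to $O(N)$-invariant observables goes through correlation inequalities which are unavailable for $N\geq5$. We replace them by Harnack's inequality, applied in a domain of complex magnetic fields supplied by a Lee--Yang theorem, and by an exploration which turns any boundary condition into a random field orthogonal to a fixed axis. For the continuum Linear Sigma Model, the same method bounds all truncated correlations by the two-point function, for every $N$.
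\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Given an integer $N\geq2$, a finite set $\Lambda\subset\Z^2$ and a configuration $\xi$ of unit vectors outside $\Lambda$, the spin $O(N)$ model with boundary condition $\xi$ is the probability measure
\begin{equation}\label{eq:model}
d\mu^\xi_\Lambda(\sigma)\propto\exp\Big(\sum_{xy}J_{xy}\,\sigma_x\cdot\sigma_y\Big)\prod_{x\in\Lambda}d\sigma_x .
\end{equation}
Here $d\sigma_x$ is the uniform probability measure on the sphere $\Sph\subset\R^N$, the sum runs over the nearest neighbor edges meeting $\Lambda$, we set $\sigma=\xi$ outside $\Lambda$, and $0\leq J_{xy}\leq\beta$. A \emph{Gibbs measure} is a law on $(\Sph)^{\Z^2}$ whose conditional distributions in finite sets are given by \eqref{eq:model}. The homogeneous model $J\equiv\beta$ is the standard lattice regularization of the Non-Linear Sigma Model. Trading the constraint $|\sigma_x|=1$ for a quartic potential leads to the Linear Sigma Model, which can be constructed directly on $\R^2$.

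In their study of the large $N$ limit of the Linear Sigma Model, Delgadino and Smith \cite{DS} single out two questions on infinite volume states. For \eqref{eq:model} they read as follows.
\begin{itemize}
\item (Uniqueness) Is there only one Gibbs measure?
\item (Mass Gap) Does the covariance of two arbitrary local observables decay exponentially in their distance?
\end{itemize}
Following Polyakov \cite{Pol}, both answers are expected to be positive for all $N\geq3$ and all $\beta$. For a long time, the evidence at low temperature came from the regime of large $N$. Kupiainen \cite{Kup} obtained exponential decay for $N$ large depending on $\beta/N$, and \cite{DS} shows that each component of the continuum model becomes a massive free field as $N\to\infty$. The situation changed with the following theorem, which we use as a black box.

\begin{theorem}[OpenAI \cite{OAI}]\label{thm:ED}
Let $N\geq3$ and $\beta>0$. There exist $C_0,m>0$ such that for every finite $D\subset\Z^2$ and all couplings $0\leq J_{xy}\leq\beta$, the model on $D$ with free boundary conditions satisfies
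\begin{equation}\label{eq:ED}
\langle\sigma^1_x\sigma^1_y\rangle\leq C_0e^{-m|x-y|},\qquad x,y\in D.
\end{equation}
\end{theorem}

An independent proof, for couplings of product form, is due to Ding, Huang and Yang \cite{DHY}. They also treat constant boundary conditions, and raise the question of general ones in \cite[Remark 1.3]{DHY}. For $N\geq4$, Pei \cite{Pei} obtains decay of the one-point function under every boundary condition.

These results concern observables which change sign under a reflection of the spins. They do not control invariant observables such as the energy $\sigma_x\cdot\sigma_y$, and they leave room for the coexistence of several $O(N)$-invariant phases. This possibility cannot be dismissed on grounds of symmetry, since it occurs for suitable non-linear nearest neighbor interactions \cite{vES}. For $N\leq4$ the correlation inequalities of \cite{Gin,Dun76} are available, and for $N=4$ a unique periodic limit with a full gap is obtained in \cite{OAI4}. For $N\geq5$ no such inequalities are known, and Ginibre's inequality itself is false for $N\geq3$ \cite{Syl}.

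The main result of this work answers both questions without any restriction on $N\geq3$ or $\beta$. Its essential content is the range $N\geq5$. We write $\Lambda_n=[-n,n]^2\cap\Z^2$.

\begin{theorem}\label{thm:main}
Let $N\geq3$, $\beta>0$ and $0\leq J_{xy}\leq\beta$. The model \eqref{eq:model} has exactly one Gibbs measure $\mu$. There exist $C,c>0$, depending only on $N$ and $\beta$, such that for all $n\geq1$, all finite $\Lambda\supset\Lambda_{7n}$, all boundary conditions $\xi$ and all bounded measurable functions $F$ of the spins in $\Lambda_n$,
\begin{equation}\label{eq:main}
|\mu^\xi_\Lambda(F)-\mu(F)|\leq Ce^{-cn}\mu(|F|).
\end{equation}
In particular, for every bounded measurable function $H$ of the spins outside $\Lambda_{7n}$,
\[
|\mu(FH)-\mu(F)\mu(H)|\leq Ce^{-cn}\mu(|F|)\,\mu(|H|).
\]
\end{theorem}

We can also identify the gap. No state, invariant or not, is lighter than the one created by a single spin.

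\begin{corollary}\label{cor:gap}
Let $N\geq3$ and $J\equiv\beta>0$.
\begin{enumerate}
\item The measures with periodic or free boundary conditions converge to $\mu$.
\item The limit $m_*=-\lim_n\frac1n\log\mu(\sigma^1_0\sigma^1_{(n,0)})$ exists in $(0,\infty)$, and the transfer operator of $\mu$ has norm exactly $e^{-m_*}$ on the orthogonal complement of the constants.
\item The free energy is a $C^\infty$ function of $\beta\in(0,\infty)$.
\end{enumerate}
\end{corollary}

The last two assertions rest on an inequality which holds on any graph, and also in the continuum. For $N=1$, bounds of this type were derived from the FKG inequality by Lebowitz \cite{Leb} and Simon \cite{Sim}. As in \cite{DS}, a \emph{periodic state} of the Linear Sigma Model is a subsequential limit of the continuum measures on tori of growing size.

\begin{theorem}\label{thm:dom}
Let $N\geq2$ and consider a spin $O(N)$ model on a finite set, with arbitrary couplings $J_{xy}\geq0$ and no external field. If $P$ is a polynomial in $(\sigma_x)_{x\in A}$ and $Q$ is a polynomial in $(\sigma_y)_{y\in B}$, then
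\begin{equation}\label{eq:dom}
|\langle PQ\rangle-\langle P\rangle\langle Q\rangle|\leq C\sum_{x\in A,\,y\in B}\langle\sigma^1_x\sigma^1_y\rangle,
\end{equation}
where $C$ depends only on $N$ and on the two polynomials. The same bound holds in every periodic state of the Linear Sigma Model on $\R^2$, with $\sigma_x=\Phi(f_x)$ for non-negative $f_x\in C_c^\infty(\R^2)$, and with $C$ depending in addition on an upper bound for the variances of the $\Phi(f_x)$.
\end{theorem}

Thus for polynomial observables, the mass gap problem in the continuum is equivalent to the decay of the two-point function, for every $N$. We do not prove that decay in the continuum. Nor do we address the analyticity of the free energy or the dependence of $m_*$ on $\beta$.

Our proofs use no monotonicity in the couplings. The starting point is a Lee--Yang theorem \cite{LY} for complex vector fields with $\Re h^1>|\Im h^\perp|$. The Lee--Yang property is classical for $N=2,3$, and domains of this kind go back to work on those cases \cite{DN,Dun79,LS}. They are tubes over a Lorentz cone, and so belong to the theory of polynomials which are stable with respect to a cone \cite{JT}. For general $N$ we know of no published statement to cite, so Section \ref{sec:LY} contains a proof. We make no claim of priority for this step.

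The Lee--Yang theorem is traditionally used to obtain a mass gap in a non-zero field, as in \cite{GRS}. Our main observation is that it also gives strong information at zero field. The magnetization is a holomorphic function of all the fields with non-negative real part. It therefore obeys Harnack's inequality, with a constant independent of the number of sites at which the field is changed. As a result, a field orthogonal to $e_1$ along a boundary of length $n$ changes the correlation of $\sigma^1$ with that boundary by at most a power of $n$, although it can change the partition function by a factor exponential in $n$. Such a loss is harmless against \eqref{eq:ED}.

In Section \ref{sec:plane} we reduce arbitrary boundary conditions to fields of this kind, using the random cluster representation of the signs of $\sigma^1$ \cite{ES,Wol}. A closed edge turns out to act on its endpoint as a mixture of fields orthogonal to $e_1$. It remains to show that the cluster of the boundary stays close to the boundary, which we do by first lowering the cost of the boundary condition from $e^{O(n)}$ to $e^{O(\sqrt n)}$. Section \ref{sec:dom} proves Theorem \ref{thm:dom} and Corollary \ref{cor:gap}, and Appendix \ref{app} collects some elementary lemmas.

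\subsection{Notation}
We write $z=(z^1,z^\perp)\in\C\times\C^{N-1}$ and denote by $e_1,e_2$ the first two basis vectors. The product $z\cdot z'$ is bilinear, while $|z|$ is the Hermitian norm. On $\Z^2$, $|x|$ is the supremum norm. For a finite set $V$, couplings $J_{xy}\geq0$ and a field $h\in(\C^N)^V$, let
\[
Z(h)=\int\exp\Big(\sum_{xy}J_{xy}\,\sigma_x\cdot\sigma_y+\sum_{x}h_x\cdot\sigma_x\Big)\prod_{x\in V}d\sigma_x .
\]
When $Z(h)\neq0$, the normalized expectation is $\langle\cdot\rangle_h$, and $\langle\cdot\,;\cdot\rangle_h$ is the covariance. A vector or a field is \emph{transverse} if it is real and orthogonal to $e_1$. For transverse $h$ we set
\[
G_h(x,y)=\langle\sigma^1_x\sigma^1_y\rangle_h .
\]
If $V=D\subset\Z^2$ and only the edges inside $D$ are used, we write $Z_D$ and $G_{D,h}$. Unless stated otherwise, $C,c>0$ depend only on $N$ and $\beta$ and may change from line to line.

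\section{The Lee--Yang Theorem and Transverse Fields}\label{sec:LY}

Throughout this section $N\geq2$, and the finite set $V$ and the couplings $J_{xy}\geq0$ are arbitrary. Define
\[
\cT=\{z\in\C^N:\Re z^1>|\Im z^\perp|\},\qquad
\cK=\{(t,ia):t\in\R,\ a\in\R^{N-1},\ |a|\leq t\}.
\]
The set $\cT$ is an open convex cone, and $z+sv\in\cT$ whenever $z\in\cT$, $v\in\cK$ and $\Re s\geq0$. Moreover,
\begin{equation}\label{eq:nonnull}
z\cdot z\neq0\qquad\text{for }z\in\cT .
\end{equation}
Indeed, if $z=x+iy$ and $z\cdot z=0$, then $x$ and $y$ are orthogonal and of equal length. Bessel's inequality gives $(x^1)^2+(y^1)^2\leq|y|^2$, that is $|x^1|\leq|y^\perp|$.

\begin{theorem}\label{thm:LY}
For all $h\in\cT^V$ and $v\in\cK^V$,
\begin{equation}\label{eq:LY}
Z(h)\neq0\qquad\text{and}\qquad\Re\Big\langle\sum_xv_x\cdot\sigma_x\Big\rangle_h\geq0 .
\end{equation}
\end{theorem}

\begin{remark}\label{rem:closure}
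We will often need \eqref{eq:LY} on the boundary of $\cT^V$. The inequality extends by continuity to all points of the closure at which $Z\neq0$. Furthermore, let $\theta\mapsto h(\theta)$ be a holomorphic map from a connected domain into the closure of $\cT^V$. If $Z(h(\theta))$ is not identically zero, then it never vanishes. This follows from Hurwitz's theorem, after adding $\epsilon e_1$ to the field at every site and letting $\epsilon\downarrow0$.
\end{remark}

\subsection{Averaging over the Sphere}
We will integrate out one spin at a time, in the spirit of the Grace-type theorems behind the scalar Lee--Yang theory \cite{LS,BB}. Let
\[
\Omega=\{z\in\cT:z\cdot z=1\},
\]
which is a complex neighborhood of the upper hemisphere in the complexified sphere.

\begin{proposition}\label{prop:grace}
The complex manifold $\Omega$ is connected. Let $\Theta$ be a connected complex manifold, and let $p(z,\theta)$ be a polynomial of degree at most $n$ in $z\in\C^N$, with coefficients holomorphic in $\theta\in\Theta$. If $p$ has no zero in $\Omega\times\Theta$, then $\theta\mapsto\int_{\Sph}p(\sigma,\theta)\,d\sigma$ either has no zero or vanishes identically.
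\end{proposition}

The proof extends $p$ to a solution of the wave equation and applies a maximum principle to its zeros. For $X=(X_+,X_-,X_\perp)\in\C\times\C\times\C^{N-1}$, set
\[
q=X_+X_--X_\perp\cdot X_\perp,\qquad
H=\tfrac12(|X_+|^2+|X_-|^2)-|X_\perp|^2,\qquad
\Box=4\partial_+\partial_--\Delta_\perp,
\]
and
\[
\cU=\{|q|<H,\ |X_+|>|X_-|\},\qquad
\cN=\{X\neq0:\ q=0,\ H\geq0,\ |X_+|\geq|X_-|\}.
\]
The form $q$ has signature $(2,N-1)$ on the real subspace $E=\{X_-=\overline{X_+},\ X_\perp\in\R^{N-1}\}$. If $X=Y+iY'$ with $Y,Y'\in E$, the Gram matrix of $Y,Y'$ has eigenvalues $\frac12(H\pm|q|)$. Hence $|q|<H$ says that $Y,Y'$ span a positive definite plane. Such a plane projects bijectively onto the coordinate $X_+\in\C\cong\R^2$, and the projections of $Y,Y'$ span an area $\frac14\big||X_+|^2-|X_-|^2\big|$. Therefore
\begin{equation}\label{eq:orient}
|q|<H\quad\Longrightarrow\quad|X_+|\neq|X_-| .
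\end{equation}
It follows that the identity component of the orthogonal group of $(E,q)$, which preserves $q$, $H$ and $\Box$, also preserves $\cU$. This group acts transitively on positive definite planes.

\begin{lemma}\label{lem:max}
Let $F$ be a homogeneous polynomial on $\C^{N+1}$ with $\Box F=0$. If $F$ has no zero in $\cN$, then it has no zero in $\cU$.
\end{lemma}

\begin{proof}
Suppose that $F$, of degree $n$, has zeros in $\cU$. Let $\rho_0<1$ be the infimum of $\rho=|q|/H$ over these zeros.

\step{1} \emph{The infimum is attained.} A minimizing sequence of unit vectors has a limit point $X$ with $F(X)=0$, $H\geq0$, $|q|\leq\rho_0H$ and $|X_+|\geq|X_-|$. Since $X\notin\cN$, we have $q(X)\neq0$. Thus $0<|q|<H$, and $X\in\cU$ by \eqref{eq:orient}. We move the plane of $X$ to $\{X_\perp=0\}$, rotate within that plane and multiply by a scalar. After composing $F$ with this transformation, we may assume that
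\[
X=(1,r,0),\qquad 0<r<1,\qquad\rho_0=\frac{2r}{1+r^2},
\]
and that $F$ has no zero in $\cU\cap\{\rho<\rho_0\}$.

\step{2} \emph{The zero is simple.} The differential of $\rho$ at $X$ is a positive multiple of $\Re\ell$, where $\ell(Y)=Y_--rY_+$. Let $F_k(Y)=\lim_{\epsilon\downarrow0}\epsilon^{-k}F(X+\epsilon Y)$ be the first non-zero Taylor term of $F$ at $X$. By Hurwitz's theorem $F_k$ has no zero in $\{\Re\ell<0\}$, and by homogeneity it has none in $\{\ell\neq0\}$. Hence $F_k$ is a multiple of $\ell^k$. We have $\Box F_k=0$, while $\Box\ell^k=-4rk(k-1)\ell^{k-2}$, so $k=1$. In particular $\partial_-F(X)\neq0$ and $\nabla_\perp F(X)=0$.

\step{3} \emph{Second derivatives.} The polynomial $f(\zeta)=F(1,\zeta,0)$ has a simple zero at $r$, and its other zeros $\zeta_j$, at most $n-1$ in number, satisfy $|\zeta_j|\geq r$. Therefore
\[
\Re\frac{rf''(r)}{f'(r)}=2\sum_j\Re\frac1{1-\zeta_j/r}\leq n-1 .
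\]
Euler's identity for $\partial_-F$ gives $\partial_+\partial_-F(X)=(n-1)f'(r)-rf''(r)$, so that
\begin{equation}\label{eq:long}
\Re\frac{\partial_+\partial_-F(X)}{\partial_-F(X)}\geq0 .
\end{equation}
Next let $e$ be a coordinate vector of $\R^{N-1}$. By the implicit function theorem, $F$ vanishes along a curve $(1,\zeta(s),se)$, with $s$ real and small, where
\[
\zeta(s)=r+\gamma s^2+O(s^3),\qquad\gamma=-\frac{\partial_e^2F(X)}{2\partial_-F(X)} .
\]
Along this curve $\rho\geq\rho_0$, that is $2|\zeta-s^2|\geq\rho_0(1+|\zeta|^2-2s^2)$. The terms of order $s^2$ yield $(1-r\rho_0)\Re\gamma\geq1-\rho_0$, hence $\Re\gamma>0$. Summing over $e$ and adding \eqref{eq:long}, we find that $\Box F(X)/\partial_-F(X)$ has strictly positive real part. This contradicts $\Box F=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:grace}]
Use the coordinates $X=(t+z^1,t-z^1,z^\perp)$, in which $q=t^2-z\cdot z$ and $\Box=\partial_t^2-\Delta_z$. If $t=1$ and $z\cdot z=1$, then
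\[
|X_+|^2-|X_-|^2=4\Re z^1,\qquad H=2\big((\Re z^1)^2-|\Im z^\perp|^2\big).
\]
Since $t\neq0$ on $\cU$, the set $\cU\cap\{q=0\}$ consists exactly of the non-zero multiples of the points with $t=1$ and $z\in\Omega$.

For $s>1$ let $g_s(X)=(sX_+,X_-/s,X_\perp)$. This map preserves $q$ and $\Box$. On $\cN$ we have $X_+\neq0$ and
\[
H(g_sX)-H(X)=\tfrac12(s^2-1)\big(|X_+|^2-s^{-2}|X_-|^2\big)>0,
\]
so $g_s$ maps $\cN$ into $\cU\cap\{q=0\}$. As $s\to\infty$, the induced maps of $\Omega$ move every point to $e_1$. This proves that $\Omega$ is connected.

Every homogeneous polynomial is uniquely the sum of a solution of $\Box F=0$ and a multiple of $q$. Applying this to $t^np(z/t,\theta)$, we obtain a homogeneous solution $F_\theta$, holomorphic in $\theta$, which equals $p(z,\theta)$ when $t=1$ and $z\cdot z=1$. By hypothesis $F_\theta\circ g_s$ has no zero in $\cN$. Lemma \ref{lem:max} gives $F_\theta(s,r/s,0)\neq0$ for all $s>1$ and $0<r<1$. Letting $r,s\to1$, Hurwitz's theorem shows that $\theta\mapsto F_\theta(1,1,0)$ has no zero or vanishes identically.

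Finally, the average of $F_\theta$ over rotations of $z$ has the form $\sum_ka_kt^{n-2k}(z\cdot z)^k$, with $a_0=F_\theta(1,1,0)$. The wave equation reads
\[
(2k+2)(2k+N)\,a_{k+1}=(n-2k)(n-2k-1)\,a_k .
\]
Hence $\int p(\sigma,\theta)\,d\sigma=\sum_ka_k$ equals $a_0$ times a constant which depends only on $n,N$ and is at least $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LY}]
Write $[z]=z\cdot z$, and for large $n$ consider the polynomial
\[
p_n(\sigma,h)=\prod_{xy}\Big[\sigma_x+\frac{J_{xy}}{2n}\sigma_y\Big]^n\prod_x\Big[\sigma_x+\frac{h_x}{2n}\Big]^n .
\]
By \eqref{eq:nonnull} it has no zero in $\Omega^V\times\cT^V$. We integrate the spins over $\Sph$ one after the other, applying Proposition \ref{prop:grace} with the remaining spins and the fields as parameters. No partial integral vanishes identically, since it is positive when all the remaining variables equal $e_1$. Hence the polynomial $Z_n(h)=\int p_n(\sigma,h)\prod_xd\sigma_x$ has no zero in $\cT^V$.

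For $h\in\cT^V$ and $v\in\cK^V$, all zeros $s_j$ of $s\mapsto Z_n(h+sv)$ have negative real part. Thus $\Re\partial_v\log Z_n(h)=\sum_j\Re(-1/s_j)\geq0$. As $n\to\infty$, $Z_n\to Z$ locally uniformly, and $Z>0$ at real fields. Both claims now follow from Hurwitz's theorem.
\end{proof}

\subsection{Correlations in a Transverse Field}
For transverse $h$, the signs of $\sigma^1$ form a ferromagnetic Ising model in zero field, conditionally on $|\sigma^1|$ and $\sigma^\perp$. By the first Griffiths inequality, all monomials in $\sigma^1$ have non-negative expectation, and those of odd degree have expectation zero. Our first estimate says that $G_h$ dominates the covariances of the other components. For $N=2$, inequalities of this kind go back to \cite{DN}.

\begin{lemma}\label{lem:trans}
For a transverse field $h$ and transverse vectors $a,b$,
\[
|\langle a\cdot\sigma_x\,;\,b\cdot\sigma_y\rangle_h|\leq|a||b|\,G_h(x,y).
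\]
\end{lemma}

\begin{proof}
We may take $|a|=|b|=1$. Add the field $t(e_1+ib)$ at the site $y$. By Remark \ref{rem:closure}, $\Re\langle\sigma^1_x+ia\cdot\sigma_x\rangle\geq0$ for small $t\geq0$, with equality at $t=0$. The derivative at $t=0$ is therefore non-negative, and it equals $G_h(x,y)-\langle a\cdot\sigma_x;b\cdot\sigma_y\rangle_h$. Now replace $a$ by $-a$.
\end{proof}

The next estimate is the key to the paper. It is our substitute for monotonicity in the boundary condition.

\begin{proposition}\label{prop:harnack}
Let $B\subset V$ and $x\in V$. For every transverse field $h$ and every $t>0$,
\begin{equation}\label{eq:concave}
\langle\sigma^1_x\rangle_{h+te_11_B}\leq t\sum_{y\in B}G_h(x,y).
\end{equation}
If $h'$ is a transverse field which agrees with $h$ outside $B$, and $|h'_y-h_y|\leq T$ for all $y$, with $T\geq1$, then
\begin{equation}\label{eq:harnack}
\sum_{y\in B}G_{h'}(x,y)\leq14\,T^2|B|^2\sum_{y\in B}G_h(x,y).
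\end{equation}
\end{proposition}

\begin{proof}
Let $u(t,s)=\langle\sigma^1_x\rangle_{h+s(h'-h)+te_11_B}$. By Theorem \ref{thm:LY} and Remark \ref{rem:closure}, $u$ is holomorphic with non-negative real part on $\{\Re t>T|\Im s|\}$. It is real for real arguments, and $u(0,s)=0$ for real $s$. By Lemma \ref{lem:herglotz}(1), for each real $s$ the function $u(t,s)/t$ is non-increasing in $t>0$, while $t\,u(t,s)$ is non-decreasing. The first property at $s=0$ is \eqref{eq:concave}.

The map $s\mapsto e^{\pi s/2}$ sends the strip $|\Im s|<1$ onto the right half-plane. The same lemma therefore gives $u(T,1)\leq e^{\pi/2}u(T,0)$. With $\tau=1/|B|\leq T$, we obtain
\[
u(\tau,1)\leq\frac T\tau\,u(T,1)\leq e^{\pi/2}\,\frac T\tau\,u(T,0)\leq e^{\pi/2}\,\frac{T^2}\tau\sum_{y\in B}G_h(x,y).
\]
On the other hand, let $M=\sum_{y\in B}\sigma^1_y$, so that $|\tau M|\leq1$. Expanding the exponential in the numerator and using the first Griffiths inequality,
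\[
u(\tau,1)=\frac{\langle\sigma^1_xe^{\tau M}\rangle_{h'}}{\langle e^{\tau M}\rangle_{h'}}\geq\frac\tau e\sum_{y\in B}G_{h'}(x,y).
\]
Since $e^{1+\pi/2}<14$, this proves \eqref{eq:harnack}.
\end{proof}

\section{The Spin $O(N)$ Model on the Plane}\label{sec:plane}

In this section we prove Theorem \ref{thm:main}. We fix $N,\beta$ and couplings $0\leq J_{xy}\leq\beta$. The assumption $N\geq3$ enters only through \eqref{eq:ED}, which we first extend to transverse fields.

\begin{lemma}\label{lem:twosets}
Let $D\subset\Z^2$ be finite, and let $A,B\subset D$ be at distance at least $\ell\geq1$. If $h$ is transverse, supported in $A\cup B$, and bounded by $T\geq1$, then
\[
\sum_{x\in A,\,y\in B}G_{D,h}(x,y)\leq CT^4|D|^6e^{-m\ell}.
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:harnack} to pass from the zero field to $h1_B$, and sum over $x\in A$. Then apply it with the roles of $A$ and $B$ exchanged to pass from $h1_B$ to $h$. This bounds the sum by $14^2T^4|A|^2|B|^2\sum_{x\in A,y\in B}G_{D,0}(x,y)$, and we conclude by \eqref{eq:ED}.
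\end{proof}

\subsection{Exploring the Cluster of the Boundary}
We decompose the weight of an edge $xy$ as
\[
e^{J_{xy}\sigma_x\cdot\sigma_y}=e^{J_{xy}\sigma_x^\perp\cdot\sigma_y^\perp}\Big(e^{-J_{xy}|\sigma^1_x\sigma^1_y|}+2\sinh\big(J_{xy}(\sigma^1_x\sigma^1_y)_+\big)\Big),
\]
and call the edge \emph{closed} in the first term and \emph{open} in the second. This defines a joint law of spins and edges. We denote it by $\P^\xi_\Lambda$ for the model \eqref{eq:model}, and by $\P_{D,h}$ for the model with real field $h$ which uses only the edges inside $D$. We write $x\leftrightarrow y$ if an open path joins $x$ to $y$. Given the spins, the edges are independent and
\begin{equation}\label{eq:open}
\P(xy\text{ is open}\mid\sigma)\leq2\beta|\sigma^1_x||\sigma^1_y| .
\end{equation}
The sign of $\sigma^1$ is constant on each open cluster. If $h$ is transverse, these signs are independent and uniform under $\P_{D,h}$, given the edges, $|\sigma^1|$ and $\sigma^\perp$. In particular,
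\begin{equation}\label{eq:FK}
G_{D,h}(x,y)=\E_{D,h}\big[|\sigma^1_x\sigma^1_y|\,1_{x\leftrightarrow y}\big].
\end{equation}

Fix $U\subset\Lambda$. Let $\cC$ be the set of sites of $U$ joined to $\Lambda^c$ by an open path whose vertices, except the last one, lie in $U$. Put $D=\Lambda\setminus\cC$. Every edge $xy$ with $x\notin D$ and $y\in D\cap U$ is closed. Its weight thus contains the factor $e^{-b|\sigma^1_y|}$, where $b=J_{xy}|\sigma^1_x|$. By Lemma \ref{lem:mixture},
\[
e^{-b|\sigma^1_y|}=\int e^{g\cdot\sigma_y}\,\pi_b(dg)
\]
for a positive measure $\pi_b$ on transverse vectors. We insert this identity for each such edge and regard the integration variable as a further random variable $g_{xy}$. For $y\in D$, define
\begin{equation}\label{eq:field}
h_y=\sum_{x\sim y,\ x\notin D}
\begin{cases}
J_{xy}(0,\sigma^\perp_x)+g_{xy}&\text{if }y\in U,\\
J_{xy}\sigma_x&\text{if }y\notin U.
\end{cases}
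\end{equation}

\begin{lemma}\label{lem:explore}
Under $\P^\xi_\Lambda$, conditionally on $\cC$, on the spins in $\cC$ and on the variables $g_{xy}$, the spins and edges inside $D$ have law $\P_{D,h}$. The field $h$ is transverse on $D\cap U$, and for $T\geq1$,
\begin{equation}\label{eq:tail}
\P^\xi_\Lambda\big(\max_y|h_y|>T\big)\leq C|\Lambda|T^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The event that $\cC$ equals a given set imposes a condition on the edges inside $D^c$, requires the edges from $D^c$ to $D\cap U$ to be closed, and leaves all other edges free. Summing over the states of the edges from $D^c$ to $D\setminus U$, the factors which involve the spins in $D$ are exactly those defining $\P_{D,h}$. Given all spins and edges, $g_{xy}$ has law $e^{g\cdot\sigma_y+b|\sigma^1_y|}\pi_b(dg)$. Hence \eqref{eq:tail} follows from Lemma \ref{lem:mixture} and a union bound.
\end{proof}

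\subsection{Uniform Bounds on the Cluster of the Boundary}
Lemma \ref{lem:twosets} does not apply to a general boundary condition, whose first component may take both signs. Removing that component costs a factor $e^{O(n)}$ in a box of size $n$, which would overwhelm \eqref{eq:ED}. We will find a smaller box on which the cost is only $e^{O(\sqrt n)}$.

\begin{proposition}\label{prop:paths}
For all $n\geq1$ and all boundary conditions $\xi$,
\[
\P^\xi_{\Lambda_n}(0\leftrightarrow\Lambda_n^c)\leq Ce^{-cn}.
\]
\end{proposition}

\begin{proof}
We may assume that $n$ is large, and we abbreviate $\P=\P^\xi_{\Lambda_n}$.

\step{1} \emph{The cluster of the boundary is light.} Let $S$ be the sum of $|\sigma^1_x|$ over the sites $x$ joined to $\{|y|=n\}$ by an open path inside $\Lambda_n$. We claim that for some $K=K(N,\beta)$,
\begin{equation}\label{eq:light}
\P(S>Kn^{3/2})\leq e^{-n}.
\end{equation}
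Let $M=\sum_{x\in\Lambda_n}\sigma^1_x$ and $t>0$. By \eqref{eq:concave} and \eqref{eq:ED}, the derivative of $\log\E_{\Lambda_n,0}[e^{tM}]$ in $t$ is at most $Ctn^2$. Hence $\E_{\Lambda_n,0}[e^{tM}]\leq e^{Ct^2n^2}$. Averaging over the signs of the clusters turns $e^{tM}$ into a product of hyperbolic cosines, one for each cluster. At most $8n$ clusters meet $\{|y|=n\}$. Using $\cosh a\geq e^a/2$ for these and $\cosh a\geq1$ for the others, we get
\[
\E_{\Lambda_n,0}[e^{tS}]\leq2^{8n}e^{Ct^2n^2}.
\]
The law of the spins and edges inside $\Lambda_n$ under $\P$ has density at most $e^{Cn}$ with respect to $\P_{\Lambda_n,0}$. Markov's inequality with $t=n^{-1/2}$ proves \eqref{eq:light}.

\step{2} \emph{Choice of a smaller box.} For an integer $r\in[n/2,n)$, let $\cC_r$ be the set $\cC$ associated with $U=\Lambda_n\setminus\Lambda_r$, and let
\[
W_r=\sum_{x\in\cC_r,\ |x|=r+1}|\sigma^1_x| .
\]
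We have $\sum_rW_r\leq S$. On the event $S\leq Kn^{3/2}$, some $r$ therefore satisfies $W_r\leq3K\sqrt n$.

\step{3} \emph{Decay inside the smaller box.} Fix $r$, set $T=e^{mn/16}$, and condition as in Lemma \ref{lem:explore}. Suppose that $W_r\leq3K\sqrt n$ and $\max|h|\leq T$. The field $h$ vanishes in $\Lambda_{r-1}$, and $\sum_y|h^1_y|\leq\beta W_r$ by \eqref{eq:field}. Consequently $\P_{D,h}\leq e^{C\sqrt n}\,\P_{D,\tilde h}$, where $\tilde h=(0,h^\perp)$.

If $0\leftrightarrow\Lambda_n^c$, there is a self-avoiding open path in $\Lambda_r\subset D$ from $0$ to $\{|y|=r\}$. Its second vertex $x$ lies in $\Lambda_1$, and its second to last vertex $y$ satisfies $|y|\geq r-1$. These two vertices are connected without using the first or the last edge of the path. Applying \eqref{eq:open} to those two edges, then \eqref{eq:FK} and Lemma \ref{lem:twosets}, we bound the $\P_{D,\tilde h}$-probability of such a path by
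\[
C\sum_{x\in\Lambda_1}\ \sum_{y\in D\setminus\Lambda_{r-2}}G_{D,\tilde h}(x,y)\leq CT^4n^{12}e^{-mn/2}=Cn^{12}e^{-mn/4}.
\]
Summing over $r$ and using \eqref{eq:light} and \eqref{eq:tail}, we conclude that
\[
\P(0\leftrightarrow\Lambda_n^c)\leq e^{-n}+Cn\big(n^2e^{-mn/32}+n^{12}e^{C\sqrt n-mn/4}\big).\qedhere
\]
\end{proof}

\subsection{Proof of the Main Theorem}
Let $\mathcal Z(\zeta,\xi)$ be the normalizing constant of \eqref{eq:model} on the annulus $\Lambda=\Lambda_{7n}\setminus\Lambda_n$, with boundary condition $\zeta$ in $\Lambda_n$ and $\xi$ outside $\Lambda_{7n}$. For positive quantities, we write $a\simeq b$ if $|\log(a/b)|\leq Ce^{-cn}$.

\begin{proposition}\label{prop:factor}
For all large $n$ there exist positive functions $f_{\rm in},f_{\rm out}$ such that
\[
\mathcal Z(\zeta,\xi)\simeq f_{\rm in}(\zeta)f_{\rm out}(\xi)\qquad\text{for all }\zeta,\xi .
\]
\end{proposition}

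\begin{proof}
\step{1} \emph{Reduction to transverse fields.} Perform the exploration with $U=\Lambda$, so that $h$ is transverse everywhere, and set $T=e^{mn/16}$. Let $\mathcal G$ be the event that $\cC$ does not meet $\{2n<|x|\leq6n\}$ and that $\max|h|\leq T$.

If $\cC$ meets this region, then some site $z$ with $|z|=\lfloor3n/2\rfloor$ or $|z|=\lfloor13n/2\rfloor$ is connected to the complement of the box $z+\Lambda_{\lfloor n/3\rfloor}\subset\Lambda$. We condition on the spins outside this box and apply Proposition \ref{prop:paths}. A union bound over $z$, together with \eqref{eq:tail}, shows that $\mathcal G$ has probability at least $1-Ce^{-cn}$, uniformly in $\zeta$ and $\xi$.

On $\mathcal G$, call the restrictions of $\cC$ and $h$ to $\Lambda_{2n+1}$ the \emph{inner data}, and their restrictions to $\Lambda_{6n-1}^c$ the \emph{outer data}. Together they determine $D$ and $h$. Each edge with an endpoint in $D^c$ lies in one of these two regions, and the constraints which define $\cC$ and $\mathcal G$ split accordingly. Integrating out everything except the two sets of data and the spins in $D$, we obtain
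\begin{equation}\label{eq:mixture}
\mathcal Z(\zeta,\xi)\simeq\mathcal Z(\zeta,\xi)\,\P(\mathcal G)=\iint Z_D(h)\,d\varpi_\zeta\,d\varpi'_\xi .
\end{equation}
Here $\varpi_\zeta$ is a positive measure on the inner data which depends only on $\zeta$, and $\varpi'_\xi$ is a positive measure on the outer data which depends only on $\xi$.

\step{2} \emph{Factorization for transverse fields.} Fix such data. The contours $\Gamma=\{|x|=3n\}$ and $\Gamma'=\{|x|=5n\}$ lie in $D$, and $h$ vanishes on them. Let $k=Te_21_\Gamma$ and $k'=Te_21_{\Gamma'}$. Then
\[
\log\frac{Z_D(h+k+k')Z_D(h)}{Z_D(h+k)Z_D(h+k')}=\int_0^1\!\!\int_0^1\sum_{x\in\Gamma,\,y\in\Gamma'}\langle k_x\cdot\sigma_x\,;\,k'_y\cdot\sigma_y\rangle_{h+sk+tk'}\,ds\,dt .
\]
We apply Lemma \ref{lem:trans}, and then Lemma \ref{lem:twosets} with $A=D\cap\Lambda_{3n}$ and $B=D\setminus\Lambda_{5n-1}$. The right hand side is at most $CT^6n^{12}e^{-2mn}$ in absolute value, so that
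\begin{equation}\label{eq:cross}
Z_D(h)\simeq\frac{Z_D(h+k)\,Z_D(h+k')}{Z_D(h+k+k')} .
\end{equation}
By Lemma \ref{lem:pin}, in each of the three partition functions on the right we may freeze the spins at $e_2$ on the contours which carry the added field. Up to $\simeq$, this changes them only by factors which do not depend on the data. A frozen contour separates the inner from the outer data. Each of the three frozen partition functions is thus a function of the inner data times a function of the outer data. By \eqref{eq:cross}, the same holds for $Z_D(h)$ up to $\simeq$. Inserting this in \eqref{eq:mixture} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The marginal of $\mu^\xi_{\Lambda_{7n}}$ on $\Lambda_n$ has a density proportional to
\[
\exp\Big(\sum_{xy\subset\Lambda_n}J_{xy}\,\zeta_x\cdot\zeta_y\Big)\,\mathcal Z(\zeta,\xi).
\]
By Proposition \ref{prop:factor}, the normalized densities for any two boundary conditions agree up to $\simeq$. For bounded $n$ this remains true after enlarging $C$, since the densities are bounded above and below.

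The marginal on $\Lambda_n$ of any Gibbs measure is a mixture of these marginals, and so is that of $\mu^\xi_\Lambda$ for $\Lambda\supset\Lambda_{7n}$. Any two such mixtures therefore agree up to $\simeq$ as well. Letting $n\to\infty$ proves uniqueness, and existence follows from compactness. This also gives \eqref{eq:main}. The covariance bound follows by conditioning on the spins outside $\Lambda_{7n}$.
\end{proof}

\section{Domination by the Two-Point Function}\label{sec:dom}

We now turn to Theorem \ref{thm:dom}, whose proof uses only the conclusion of Theorem \ref{thm:LY}. Call a finite family $(\sigma_x)_{x\in V}$ of random vectors in $\R^N$ a \emph{Lee--Yang family} if its law is invariant under the simultaneous action of $O(N)$, and if $Z(h)=\E\exp(\sum_xh_x\cdot\sigma_x)$ is entire and satisfies \eqref{eq:LY}. Remark \ref{rem:closure} applies to such families. As in the proof of \eqref{eq:concave}, Lemma \ref{lem:herglotz}(1) gives Newman's bound \cite{New},
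\begin{equation}\label{eq:newman}
\E e^{t\sigma^1_x}\leq\exp\big(\tfrac12t^2\,\E(\sigma^1_x)^2\big),\qquad t\in\R .
\end{equation}

\subsection{Bounds for Lee--Yang Families}

\begin{proposition}\label{prop:dom}
The bound \eqref{eq:dom} holds for every Lee--Yang family, with $C$ depending only on $N$, on the two polynomials, and on an upper bound for $\E(\sigma^1_x)^2$, $x\in A\cup B$.
\end{proposition}

\begin{proof}
In this proof, constants depend on the quantities just listed. Let $v\in\cK^A$ and $w\in\cK^B$ have all their first components at most $1$. Set
\[
X=\sum_{x\in A}v_x\cdot\sigma_x,\qquad Y=\sum_{y\in B}w_y\cdot\sigma_y,\qquad\psi(s,t)=\log\E e^{sX+tY}.
\]
By \eqref{eq:newman} and H\"older's inequality, there is $r>0$ such that $|\E e^{sX+tY}-1|\leq\frac12$ for $|s|,|t|\leq r$. So $\psi$ is holomorphic and bounded there. It is real when $s$ and $t$ are both imaginary, because complex conjugation then acts on $sX+tY$ as the reflection $\sigma^1\mapsto-\sigma^1$. Let $\Psi=\partial_s\partial_t\psi$.

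Fix an imaginary $t$ with $|t|<r$. By \eqref{eq:LY} and Remark \ref{rem:closure}, the function $s\mapsto\partial_t\psi(s,t)$ extends to the right half-plane with non-negative real part. It is imaginary for imaginary $s$ with $|s|<r$. Lemma \ref{lem:herglotz}(2) gives $|\Psi(s,t)|\leq4\Psi(0,t)$ for $|s|\leq r/2$. The same argument with the variables exchanged gives $\Psi(0,t)\leq4\Psi(0,0)$ for $|t|\leq r/2$. By symmetry, we conclude that
\[
|\Psi(s,t)|\leq16\,\Psi(0,0)\qquad\text{if }|s|,|t|\leq r/2\text{ and one of }s,t\text{ is imaginary}.
\]
By Lemma \ref{lem:cross}, this bound holds on a whole bidisc of radius $cr$.

The choice $v_x=e_1$, $w_y=e_1$ at single sites shows that $\E\sigma^1_x\sigma^1_y\geq0$. By $O(N)$ invariance,
\[
\Psi(0,0)=\sum_{x,y}(v_x\cdot w_y)\,\E\sigma^1_x\sigma^1_y\leq2\Sigma,\qquad\text{where }\Sigma=\sum_{x\in A,\,y\in B}\E\sigma^1_x\sigma^1_y .
\]
Integrating in $s$ and $t$, we get $|\psi(s,t)-\psi(s,0)-\psi(0,t)|\leq C\Sigma$ on the bidisc. Since $\psi$ is bounded, it follows that
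\[
|\E e^{sX+tY}-\E e^{sX}\,\E e^{tY}|\leq C\Sigma .
\]
Cauchy's estimates give $|\E X^jY^k-\E X^j\,\E Y^k|\leq C_{j,k}\Sigma$ for all $j,k$.

Finally, a polynomial on $(\C^N)^A$ which vanishes for all admissible $v$ is zero. Hence the powers $X^j$ span the homogeneous polynomials of degree $j$ in $(\sigma_x)_{x\in A}$, and likewise for $Y^k$. This proves \eqref{eq:dom}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dom}]
The spins of a ferromagnetic $O(N)$ model form a Lee--Yang family by Theorem \ref{thm:LY}, with variances $1/N$. This proves the first assertion.

For the second we use two closure properties. First, linear combinations of a Lee--Yang family with non-negative coefficients form a Lee--Yang family, by Remark \ref{rem:closure}. Second, a limit in law of Lee--Yang families is a Lee--Yang family, as observed in the scalar case in \cite{NW}. Indeed, the terms of order $t^4$ in \eqref{eq:newman} give $\E(\sigma^1_x)^4\leq3(\E(\sigma^1_x)^2)^2$. By the Paley--Zygmund inequality, the variances stay bounded along a sequence which converges in law. By \eqref{eq:newman} and $O(N)$ invariance, the Laplace transforms then converge locally uniformly, and Hurwitz's theorem applies.

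Dunlop and Newman \cite{DN} showed, for every $N$, that a ferromagnetic $|\Phi|^4$ model on a finite lattice is a limit in law of rescaled block sums of ferromagnetic spin $O(N)$ models. A periodic state is obtained from such lattice models by two further limits in law, in the lattice spacing and in the volume. Hence $(\Phi(f_x))_x$ is a Lee--Yang family when $f_x\geq0$, and Proposition \ref{prop:dom} applies.
\end{proof}

\subsection{The Transfer Operator and the Free Energy}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
Every limit point of the periodic or free measures is a Gibbs measure, so (1) follows from uniqueness. In particular, $\mu$ inherits \eqref{eq:ED} and \eqref{eq:dom}.

As a limit of periodic measures, $\mu$ is reflection positive across vertical lines through sites and through midpoints of edges \cite{FILS}. The usual construction yields a Hilbert space, in which the polynomials in the spins of the half-plane $\{x_1\geq0\}$ are dense. Horizontal translation induces on it a positive self-adjoint contraction $\mathsf T$, the transfer operator.

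Let $e^{-m_*}$ be the top of the support of the spectral measure of $\sigma^1_0$. Since $\mu(\sigma^1_0\sigma^1_{(n,0)})$ is the $n$-th moment of that measure, $m_*$ is the limit in (2). It is positive by \eqref{eq:ED}, and finite because $\mu(\sigma^1_0\sigma^1_{(1,0)})>0$. The vertical translates of $\sigma^1_0$ have the same spectral measure, so $\mu(\sigma^1_0\sigma^1_{(n,j)})\leq e^{-m_*n}$ for all $n\geq0$ and all $j$. For a polynomial $P$ with $\mu(P)=0$, the bound \eqref{eq:dom} now gives $(P,\mathsf T^nP)\leq C_Pe^{-m_*n}$. The spectral measure of $P$ is therefore supported in $[0,e^{-m_*}]$. By density, this proves (2).

For (3), the $k$-th derivative of $\log Z_{\Lambda_n}(0)$ in $\beta$ is the sum of the joint cumulants of $\sigma_x\cdot\sigma_y$ over all $k$-tuples of edges. A $k$-tuple of diameter $L$ splits into two groups at distance at least $L/k-1$. Its cumulant is a polynomial in the moments which vanishes if the moments factorize between the two groups. By \eqref{eq:dom} and \eqref{eq:ED}, it is at most $C_ke^{-mL/k}$, uniformly in $n$ and for $\beta$ in a bounded interval. Thus all derivatives of $|\Lambda_n|^{-1}\log Z_{\Lambda_n}(0)$ are locally bounded uniformly in $n$, and the limit is smooth.
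\end{proof}

\appendix

\section{Some Elementary Estimates}\label{app}

We begin with two classical facts on holomorphic functions.

\begin{lemma}\label{lem:herglotz}
Let $\varphi$ be holomorphic on $\{\Re s>0\}$, with $\Re\varphi\geq0$.
\begin{enumerate}
\item If $\varphi$ is real on $(0,\infty)$, then $\varphi(t)/t$ is non-increasing and $t\varphi(t)$ is non-decreasing there.
\item If $\varphi$ extends holomorphically to $\{|s|<r\}$ and is imaginary on the imaginary diameter of this disc, then $|\varphi'(s)|\leq4\varphi'(0)$ for $|s|\leq r/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim is Harnack's inequality in the half-plane. For the second, the Nevanlinna representation gives $\varphi'(s)=a+\int(\lambda+is)^{-2}\,d\varrho(\lambda)$, with $a\geq0$ and a positive measure $\varrho$ on $\R$. By Stieltjes inversion, $\varrho$ gives no mass to $(-r,r)$. It remains to note that $|\lambda+is|\geq|\lambda|/2$ when $|\lambda|\geq r\geq2|s|$.
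\end{proof}

The next lemma is a simple case of the Bernstein--Siciak cross theorem.

\begin{lemma}\label{lem:cross}
There is a universal $c>0$ with the following property. Let $\Psi$ be holomorphic near $\{|s|,|t|\leq r\}$, and suppose that $|\Psi|\leq\epsilon$ at all points of this set where $s$ or $t$ is imaginary. Then $|\Psi|\leq\epsilon$ on $\{|s|,|t|\leq cr\}$.
\end{lemma}

\begin{proof}
Let $\phi$ be a conformal map of the unit disc onto $\{|z|<R,\ \Im z>0\}$ with $\phi(0)=i$. It extends continuously to the closed disc. For large $R$, the diameter has harmonic measure greater than $\frac12$ seen from $i$. After a rotation, we may therefore assume that $\phi$ is real on the upper half circle. Write $s=i(a+ib)$ and $t=i(a'+ib')$ with real $a,b,a',b'$, and apply the maximum principle to
\[
\lambda\longmapsto\Psi\big(i(a+b\phi(\lambda)),\ i(a'+b'\phi(-\lambda))\big).
\]
This function equals $\Psi(s,t)$ at $\lambda=0$, and on the unit circle one of the two arguments is imaginary. The choice $c=1/(1+R)$ keeps both arguments within distance $r$ of the origin.
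\end{proof}

We now prove the representation of a closed edge used in Section \ref{sec:plane}. It amounts to following a Brownian motion along the edge up to its first zero, as in the metric graph construction of \cite{Lup}.

\begin{lemma}\label{lem:mixture}
For $0\leq b\leq\beta$ there is a positive measure $\pi_b$ on transverse vectors, measurable in $b$, such that for all $\sigma\in\Sph$ and $T\geq1$,
\[
\int e^{g\cdot\sigma}\,\pi_b(dg)=e^{-b|\sigma^1|},\qquad\int_{|g|>T}e^{g\cdot\sigma}\,\pi_b(dg)\leq CT^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $\tau$ be the hitting time of $b$ by a standard Brownian motion. Then $\E e^{-\tau a^2/2}=e^{-b|a|}$ and $\P(\tau>T)\leq bT^{-1/2}$. Let $W$ be an independent standard Gaussian vector in $e_1^\perp$, and define $\int\phi\,d\pi_b=\E[e^{-\tau/2}\phi(\sqrt\tau\,W)]$. Completing the square and using $|\sigma^\perp|^2=1-(\sigma^1)^2$, we find
\[
\int e^{g\cdot\sigma}\phi(g)\,\pi_b(dg)=\E\Big[e^{-\tau(\sigma^1)^2/2}\,\phi\big(\sqrt\tau\,W+\tau(0,\sigma^\perp)\big)\Big].
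\]
The choice $\phi=1$ gives the identity. The choice $\phi=1_{|g|>T}$ bounds the tail by $\P(\tau+\sqrt\tau\,|W|>T)\leq CT^{-1/2}$.
\end{proof}

Finally, we quantify how a strong field freezes a spin.

\begin{lemma}\label{lem:pin}
Let $\Gamma\subset D$, and let $h$ be a real field which vanishes on $\Gamma$. Denote by $Z_D^\Gamma(h)$ the partition function with the spins on $\Gamma$ fixed to $e_2$, and let $c_T=\int e^{Te_2\cdot\sigma}d\sigma$. Then for $T\geq1$,
\[
\bigg|\log\frac{Z_D(h+Te_21_\Gamma)}{c_T^{|\Gamma|}\,Z^\Gamma_D(h)}\bigg|\leq C|\Gamma|\,T^{-1/2}.
\]
\end{lemma}

\begin{proof}
Moving the spins on $\Gamma$ from $e_2$ to $(\sigma_x)_{x\in\Gamma}$ changes the interaction by at most $4\beta\sum_{x\in\Gamma}|\sigma_x-e_2|$. Hence the ratio lies between the two numbers $(\E e^{\pm4\beta|\sigma-e_2|})^{|\Gamma|}$, where $\sigma$ has law $c_T^{-1}e^{Te_2\cdot\sigma}d\sigma$. Under this law $\E|\sigma-e_2|\leq CT^{-1/2}$. The lower bound follows from Jensen's inequality, and the upper bound from $e^{4\beta d}\leq1+Cd$ for $0\leq d\leq2$.
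\end{proof}

\end{document}
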